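\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nr}{Nr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}
\title{Stable Reduction of $X_0(N)$ at Every Prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
T.\ Tsushima computed the stable model of $X_0(p^4)$ for $p\geq 13$.
We compute the components, the dual graph and the widths of all nodes for $X_0(Np^n)$,
with no restriction on $p$, $n$ or $N$. The main case is $p=2$. There the supersingular
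components of positive genus are $y^2+y=x^3$ and $y^2+y=x^5$, and we locate them with the
different of a double cover.
\end{abstract}

\section{Introduction}
Fix a prime $p$, an integer $n\geq1$ and an integer $N\geq 1$ prime to $p$. To describe a
semistable model of $X_0(Np^n)$ over the integers of $\C_p$ is to give its components, its
dual graph, and the \emph{width} $v(\pi)$ of each node $xy=\pi$. In genus at least two, the
stable model results from successively contracting the rational components with at most two
nodes. Widths add along contracted chains.

The cases $n=1,2,3$ go back to Deligne--Rapoport \cite{DR}, Edixhoven \cite{E} and
Coleman--McMurdy \cite{CM,CM2}, the last two for $p\geq5$. Tsushima treated $X_0(p^4)$ for
$p\geq13$ in \cite{T} and for $p=5,7$ in \cite{T2}. For odd $p$, Weinstein \cite{W}
constructed semistable models at all full levels and identified the components at infinite
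level. His method does not give widths. For $p\geq5$, Helminck \cite{H} found the metric graph
that remains when all hanging trees are removed. The missing trees are what prevents the
evaluation of the Arakelov invariants in \cite{BCD} for $n\geq5$. In residue characteristic
two, Imai--Tsushima \cite{IT} treated level three.

We give the complete answer for all $p$, $n$ and $N$. It is expressed through a metric tree
$\Theta_n$ whose vertices carry curves. A vertex carries $\mathbb P^1$ unless we say otherwise.
Put
$$\psi=(p+1)p^{n-1},\qquad b_i=\min(i,n-i),\qquad F:\ y^2-y=x^{p+1}.$$
For $p=2$, the curve $F$ is the supersingular elliptic curve.

\medskip\noindent\textbf{The spine.}
Start with a path $v_0,e_0,v_1,\dots,e_{n-1},v_n$ whose edges have length $(p-1)/2$.
The vertices $v_1,\dots,v_{n-1}$ carry $F$. We add \emph{legs}, that is, edges which will end
on ordinary components. Each of $v_0,v_n$ has one leg of length $1$. For $0<i<n$ the rules are
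as follows.
\begin{itemize}
\item If $p$ is odd, $v_i$ has two legs of length $2p/(p-1)$.
\item If $p=2$ and $b_i=1$, $v_i$ has one leg of length $2$.
\item If $p=2$ and $b_i\geq2$, add a path $v_i,e_i',v_i'$. If $b_i=2$, $v_i'$ has two legs of
length $2$. If $b_i\geq3$, add two paths $v_i',e'',v''$, and give each $v''$ two legs of
length $2$. The edges of these paths have length $1/2$, and $v_i'$ and $v''$ carry $F$.
\end{itemize}

\noindent\textbf{The attached trees.}
Tables 1--3 define five rooted trees R, S, I, II, III. Their curves of positive genus have an
\emph{index} $k\geq 1$. To \emph{cut at} $k_0$ means to replace the curves of index $>k_0$ by
lines, and then to delete the edges that lead to no curve of positive genus.
\begin{itemize}
\item For $p$ odd, attach R at $e_i$, cut at $\min(i,n-1-i)$, and S at $v_i$, cut at $b_i-1$.
\item For $p=2$, attach I at $e_i$, cut at $\min(i,n-1-i)$; II at $e_i'$, cut at $b_i-1$;
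III at $v_i'$, cut at $b_i-2$; and I at each $e''$, cut at $1$.
\end{itemize}
This defines $\Theta_n$. The successive levels of the vertices are $0,1,2,\dots$ in S and III,
$0,0^*,1,1^*,\dots$ in R, and $1,1^*,2,2^*,\dots$ in I and II.

\begin{center}\small
\begin{tabular}{|c|p{3.5cm}|p{4.2cm}|p{6cm}|}\hline
 & outgoing edges & length of an outgoing edge & curves of index $k$\\ \hline
R & $2(p+1)$ at the root, $p$ elsewhere &
$(p+1)p^{2j-\lfloor j/2\rfloor}/4$ at level $j$, and $p$ times this at $j^*$ &
$y^p-y=x^2$ at level $(k-1)^*$\\ \hline
S & $p+1$ at the root, $p^3$ at odd levels, $p$ elsewhere &
$p^{2j+1-\lfloor j/2\rfloor}$ at level $j$ &
at level $k$: $y^p-y=x^{p+1}$ for odd $k$, and $y^p-y=x^2$ for even $k$\\ \hline
III & $6$ at the root, $4$ elsewhere & $2^{2j+1-\lceil j/2\rceil}$ at level $j$ &
even $k\geq2$: $F$ at level $k$. Odd $k\geq3$: each vertex of level $k-1$ has four further
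edges, as long as its other outgoing edges, ending in $F$\\ \hline
\end{tabular}\\[3pt]
Table 1: The trees R, S and III.
\end{center}

\begin{center}\small
\begin{tabular}{|c|cccccccccc|}\hline
level&$1$&$1^*$&$2$&$2^*$&$3$&$3^*$&$4$&$4^*$&$5$&$5^*$\\ \hline
I&$3;1$&$1;1$&$2;2$&$1;2$&$4;4$&$1;4$&$2;8$&$1;8$&$4;16$&$2;32$\\
II&$3;1$&$1;1$&$2;2$&$1;2$&$8;8$&$1;8$&$2;16$&$2;32$&$4;64$&$1;64$\\ \hline
\end{tabular}\\[4pt]
\begin{tabular}{|c|cccc|}\hline
level $(s\geq3)$&$2s$&$(2s)^*$&$2s+1$&$(2s+1)^*$\\ \hline
I&$2;\ 8^{s-1}$&$2;\ 2\cdot8^{s-1}$&$2;\ 2\cdot8^{s-1}$&$2;\ 4\cdot8^{s-1}$\\
II&$2;\ 2\cdot8^{s-1}$&$2;\ 4\cdot8^{s-1}$&$4;\ 8^s$&$1;\ 8^s$\\ \hline
\end{tabular}\\[3pt]
Table 2: The trees I and II. An entry $a;\ell$ means $a$ outgoing edges of length
$\frac38\ell$. We write $\ell(r)$ for $\ell$ at level $r$.
\end{center}

\begin{center}\small
\begin{tabular}{|c|c|c|p{9.3cm}|}\hline
tree&index $k$&level&what is added at each vertex of this level\\ \hline
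I, II&$1$&$1^*$&an edge of length $1/3$ ending in $F$\\
I&$2$&$2^*$&an edge of length $2$ ending in $y^2+y=x^5$\\
I&$3$&$3^*$&an edge of length $4$, followed by two of length $16/3$ ending in $F$\\
I&$4$&$4^*$&an edge of length $8$, followed by four of length $16$ ending in $F$\\
I&$\geq5$&$k^*$&two edges of length $\ell(k^*)$, each followed by two of length $\ell(k+1)$ ending in $F$\\
II&$2$&$2$&two edges of length $4$ ending in $y^2+y=x^5$\\
II&odd, $\geq3$&$k^*$&an edge of length $\ell(k^*)$ ending in $F$\\
II&even, $\geq4$&$k$&two edges of length $\ell(k)$, each followed by two of length $\ell(k^*)$ ending in $F$\\ \hline
\end{tabular}\\[3pt]
Table 3: The tails of I and II. Lengths are in units of $3/8$.
\end{center}

The ordinary components are known from \cite[Ch.~13]{KM}. For $0\leq i\leq n$, let $H_i$ be the
$2$-torsion subgroup of $(\Z/p^{b_i})^\times$. There are $|H_i|$ components of type $i$, each
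the quotient by $H_i$ of the Igusa curve of level $p^{b_i}$ over $X_0(N)$. They correspond to
the legs that branch off at $v_i$.

\begin{theorem}\label{main}
For a supersingular point $\mathfrak s$ of $X_0(N)$ in characteristic $p$, let
$G_{\mathfrak s}=\mathrm{Aut}(\mathfrak s)/\{\pm1\}$ act on $\Theta_n$ as in
Proposition \ref{aut}. The curve $X_0(Np^n)$ has a semistable model whose dual graph is the
union of the trees $\Theta_n/G_{\mathfrak s}$, with each leg joined to the corresponding
ordinary component. The component at a vertex is the quotient of its curve by its stabilizer.
An edge of length $l$ whose stabilizer has order $e$ gives a node of width $el/\psi$.
\end{theorem}

As in \cite{CM,T}, we exhibit components until the genus is exhausted. Section 2 collects the
tools. Section 3 determines the metric and the stabilizers on the tree spanned by the CM points
at infinite level. The coordinates and the use of neighbourhoods of CM points come from
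\cite{W}, and the view of CM points as linear subspaces also underlies \cite{Li}. Section 4
finds the components on this tree, which settles odd $p$. For $p=2$ they account for only part
of the genus, and Section 5 finds the rest. Section 6 completes the proof. We work over $\C_p$
and do not discuss the field of definition of the model.

\medskip\noindent\emph{Notation.}
We normalize $v(p)=1$ and write $w$ for the valuation of the tilt $\C_p^\flat$. Curves are
Berkovich curves. The genus of a point is that of its residue curve, and a \emph{branch} at a
point is a component of its complement. Residue curves are considered up to purely inseparable
maps. This is harmless, as all curves in the theorem are defined over $\F_p$. Let $D$ be the
quaternion division algebra over $\Q_p$, with reduced trace $\Tr$, reduced norm $\Nr$,
uniformizer $\Pi$ and valuation $\ord=v\circ\Nr$. Thus $\ord p=2$. A superscript $1$ denotes
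elements of norm one. For an integer $j$, define $j^*$ by $p^{j^*}=(p^j+p^{j+1})/2$.

\section{Preliminaries}
\subsection{The Lubin--Tate curve}
Let $M$ be a connected component over $\C_p$ of the Lubin--Tate space of height two at infinite
level. It is the inverse limit of the wide open curves $M_K=M/K$, for open
$K\subset\SL_2(\Z_p)$. Write
$g=\left(\begin{smallmatrix}\alpha&\beta\\ \gamma&\epsilon\end{smallmatrix}\right)$ and
$$K_{A,B}=\{g\in\SL_2(\Z_p):\ v(\gamma)\geq A,\ v(\beta)\geq B\}.$$
For $A+B=n$, the curve $M_{K_{A,B}}$ is the tube $W(p^n)$ of a supersingular point at level
$\Gamma_0(p^n)$, in the presence of a rigid auxiliary level structure. We use three known facts.

\smallskip\noindent(A) (\cite[\S2]{W}, \cite[\S2]{BW}.)
The tilt of $M$ is the locus $\langle X,Y\rangle=t$ in the perfectoid open bidisc over
$\C_p^\flat$, where
$$\langle X,Y\rangle=\sum_{i\in\Z}\pm X^{p^i}Y^{p^{1-i}},\qquad w(t)=p^2/(p-1).$$
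The signs alternate, and sums are taken in the relevant formal group. The coordinates $X,Y$ lie
in a $D$-vector space, with $w(hX)=p^{\ord h}w(X)$. The pairing is $\Q_p$-bilinear and
alternating, and $\langle hX,hY\rangle=\Nr(h)\langle X,Y\rangle$. The Drinfeld parameters
$X_j,Y_j$ of level $p^j$ are congruent to $X^{1/p^{2j}},Y^{1/p^{2j}}$ modulo the maximal ideal
of the deformation ring of level zero. The group
$\mathcal G=\{(g,h)\in \mathrm{GL}_2(\Q_p)\times D^\times:\det g\,\Nr h=1\}$ acts by
$$(X,Y)\mapsto\bigl(h(\epsilon X+\gamma Y),\ h(\beta X+\alpha Y)\bigr).$$

\noindent(B) The CM points are those with $Y=\delta X$ for some $\delta\in D\setminus\Q_p$.
Put $L=\Q_p(\delta)$ and $Q(a)=\langle a,\delta a\rangle$. By Lubin--Tate theory in height one
(see \cite[\S2]{W}), $Q$ is an $L^1$-torsor of punctured perfectoid discs: it is the tilt of
the extension $L^{\rm ab}/\Q_p^{\rm ab}$. Let $\kappa$ be the leading exponent of $Q$. If
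$\Z_p[\delta]$ has index $p^f$ in $\mathcal O_L$, then (A) gives $\kappa=(p+1)p^f$ for
unramified $L$ and $\kappa=2p^{f+1}$ for ramified $L$.

\smallskip\noindent(C) The curves $M_K$ contain no loop. Indeed, $H^1_c$ of the Lubin--Tate
tower consists of the supercuspidal part and of twists of the Steinberg representation, each
paired with a character of the Weil group (\cite{Ca}, \cite[\S4]{Da}). So the monodromy
operator vanishes on it, whereas a loop would make it nonzero by the Picard--Lefschetz formula.

\subsection{Double covers in residue characteristic two}
Let $p=2$ and let $W'\to W$ be an \'etale double cover. Let $\lambda(P)$ be twice the valuation
of the different at $P\in W$. The following facts are standard (\cite{Ra}, \cite{CTT}).
The function $\lambda$ is continuous and vanishes where the cover splits. If the cover is given
by $\sqrt f$, where $0<v(f-1)<2$ at $P$ and the rescaled reduction of $f-1$ is not a square,
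then $\lambda(P)=2-v(f-1)$. Let $\mathcal B$ be a relatively compact branch along whose initial
segment the cover is nonsplit, and let $\mathcal B'$ be its preimage. By the Riemann--Hurwitz
formula,
\begin{equation}\label{slope}
\lambda\text{ decreases into }\mathcal B\text{ with slope }1+2g(\mathcal B')-4g(\mathcal B).
\end{equation}
Suppose $\mathcal B$ is a disc with boundary $P$. Along a path from $P$, the cover is nonsplit
exactly up to the first zero of $\lambda$, at distance $R$ say. Hence
\begin{equation}\label{int}
\lambda(P)=\int_0^R(1+2\mu(q))\,dq,
\end{equation}
where $\mu(q)$ is the genus of the cover over the branch that the path enters at distance $q$.
A point of genus $g>0$ lies over such a first zero. Its curve is $y^2+y=f(x)$, with $f$ a
polynomial of degree $2g+1$.

\begin{lemma}\label{disp}
Let $\sigma$ be an automorphism of a disc with boundary $P$, with no fixed $\C_p$-point.
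\begin{enumerate}
\item There is a number $R(\sigma)$ such that $\sigma$ fixes a point of type $2$ or $3$ if and
only if its distance from $P$ is at most $R(\sigma)$.
\item Suppose that the disc is closed, that $\sigma$ lifts to a double cover, and that
$\lambda(P)<R(\sigma)$. Then one of the two lifts fixes all points over the fixed points in 1.
\end{enumerate}
\end{lemma}
\begin{proof}
For a coordinate $z$, the function $\sigma z-z$ has no zero, so it has a constant valuation
$R(\sigma)$. This gives 1. For 2, write the cover as $\sqrt f$ with $v(f-1)\geq2-\lambda(P)$.
Then $v(\sigma^*f/f-1)>2$, so the binomial series for $(\sigma^*f/f)^{1/2}$ converges and
defines a lift. On a subdisc at distance $R(\sigma)$ with centre $z_0$, the two sheets are given
by the binomial series for $\pm(f/f(z_0))^{1/2}$, and this lift preserves each of them. It
therefore also fixes the points between these sheets and the boundary.
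\end{proof}

\section{The tree of CM points}
\subsection{Shape and stabilizers}
Let $\Gamma$ be the absolute Galois group of $\overline\F_p((t))$, acting on $\C_p^\flat$. Its
action on $M$ commutes with $\mathcal G$. By (A), $M/\Gamma$ is a subtree of the valuative tree
of $\overline\F_p[[X,Y]]$ (see \cite{FJ}). For $\delta\in D$ and $r\in\mathbb R$, let
$\nu(\delta,r)\in M/\Gamma$ be the valuation which is monomial in $X$ and $Y-\delta X$, with
$w(Y-\delta X)=p^rw(X)$. It depends only on $r$ and on the ball
$\{\delta':\ord(\delta'-\delta)\geq r\}$. These valuations form the tree of balls of $D$, and
those with $\delta\in\Q_p$ form the Bruhat--Tits tree of $\SL_2(\Q_p)$. Let $T\subset M$ be the
preimage of the tree of balls.

\begin{lemma}\label{tree}
Two points of $M$ are joined by a unique arc, and compact connected subsets of $M$ are convex.
Each point of the Bruhat--Tits tree has exactly one preimage in $M$.
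\end{lemma}
\begin{proof}
At each full level $p^j$, $j\geq1$, the group $\SL_2(\Z_p)\times\Gamma$ acts on a tree, has a
finite orbit and fixes no end. Its fixed set is thus nonempty and compact. Passing to the limit
gives a fixed point $o\in M$. Lifting arcs from the disc $M/\SL_2(\Z_p)$ joins every point to
$o$. By (C), the intersection of two compact connected sets is connected in every $M_K$, hence
in $M$. This proves the first assertion. Now $\Gamma$ fixes the convex hull of $\SL_2(\Q_p)o$
pointwise. The image of this hull is an $\SL_2(\Q_p)$-stable subtree, so it contains the axes of
all hyperbolic elements.
\end{proof}

Fix $\delta\in\mathcal O_D\setminus\Z_p$ and a CM point $P_\delta=(a_0,\delta a_0)$. Put
$\theta=\delta-\bar\delta$, and let $d$ be the exponent of the different of $L$. Introduce
coordinates by $X=a+\xi$ and $Y=\delta a+\bar\delta\xi$. The cross terms in
$\langle X,Y\rangle$ cancel, and the equation of $M$ becomes
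\begin{equation}\label{eq}
Q(a)-Q(\xi)=t .
\end{equation}
By Lemma \ref{tree}, the ray $\nu(\delta,\cdot)$ has a unique lift ending at $P_\delta$. We
parametrize this lift as $P(\rho)$, where $\rho=r-\ord\theta$. Let $U(\rho)$ be the stabilizer
of $P(\rho)$ in $L^1\subset D^1$. By (B), the fibre over $\nu(\delta,r)$ is $L^1/U(\rho)$. For
$\rho>0$, define $m=m(\rho)$ by
$$p^\rho=\int_{L^1}p^{\min(m,\,\ord(l-1))}\,dl ,\qquad \mathrm{vol}(L^1)=1.$$

\begin{proposition}\label{stab}
Let $\rho>0$ and $\sigma\in\mathcal G$. Write the coordinates $(a,\xi)$ of $\sigma P_\delta$ as
$(ua_0,ca_0)$ with $u,c\in D$. Then $\sigma$ fixes $P(\rho)$ if and only if
$$\ord c\geq\rho\quad\text{and}\quad\ord(u-1)\geq m(\rho).$$
\end{proposition}
\begin{proof}
The function $w(Q(a)-t)$ is the potential of a measure of mass $\kappa$ on the zero set
$L^1a_0$, as one sees by truncating $Q$. This measure is $L^1$-invariant, so
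\begin{equation}\label{jensen}
w(Q(a)-t)=\kappa\int_{L^1}w(a-la_0)\,dl .
\end{equation}
We also have $w(Q(\xi))=\kappa w(\xi)$. By \eqref{eq}, the region $w(\xi)\geq p^\rho w(a)$ is
therefore the disjoint union of the distinct $L^1$-translates of
$$Z=\{w(\xi)\geq p^\rho w(a_0),\ w(a-a_0)\geq p^{m}w(a_0)\}\subset M.$$
The compact group of maps $\xi\mapsto l\xi$, $l\in L^1$, acts on $Z$. It has the fixed point
$P_\delta$, and the quotient is a disc in the coordinate $a$. So $Z$ is connected.

The arc between two distinct points over $\nu(\delta,r)$ passes through smaller values of $r$.
As $Z$ is convex, $P(\rho)$ is its only point over $\nu(\delta,r)$. Thus $Z$ consists of
$P(\rho)$ and the points beyond it. Hence $\sigma$ fixes $P(\rho)$ exactly when
$\sigma P_\delta\in Z$.
\end{proof}

By Hilbert's Theorem 90, the values of $\ord(l-1)$ on $L^1$ are $0,2,4,\dots$ for unramified
$L$, with successive indices $p+1,p,p,\dots$. For ramified $L$ they are $d-1,d,d+2,d+4,\dots$,
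with indices $2,p,p,\dots$. This gives the following values.
\begin{itemize}
\item Let $L$ be unramified. Then $m(j)=2j$, and $[L^1:U]=(p+1)p^{j}$ on $(j,j+1]$.
\item Let $L$ be ramified. For $\rho\leq d-1$ we have $U=L^1$, and $m(\rho)=\rho$ if $\rho>0$.
For integers $j\geq d-1$,
$$m(j)=2j-d+1,\qquad m(j^*)=2j-d+2 .$$
The index $[L^1:U]$ becomes $2$ after $\rho=d-1$ and is multiplied by $p$ after each such $j^*$.
\end{itemize}
For $h\in D^1$, the numbers $u,c$ are the components of $h$ in $D=L\oplus L^\perp$. For
$g\in\SL_2(\Z_p)$ with $\alpha$ a unit, they are given by
\begin{equation}\label{uc}
c=\frac{(\epsilon-\alpha)\delta+\gamma\delta^2-\beta}{\theta},\qquad
u-1=\frac{(\alpha-1)^2+\beta\gamma}{2\alpha}+\frac{(\alpha-\epsilon)\Tr\delta}{2\theta}
+\frac{\beta-\gamma\Nr\delta}{\theta}.
\end{equation}

\subsection{The metric and the residue curves}
Give $\SL_2(\Z_p)$ volume one. For $K'\subset K$, the map $M_{K'}\to M_K$ multiplies lengths at
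$P$ by its local degree $[K_P:K'_P]$. So there is a $\mathcal G$-invariant length element $ds$
on $T$ such that the length element of $M_K$ is $\mathrm{vol}(K_P)\,ds$.

\begin{proposition}\label{metric}
Off the Bruhat--Tits tree, $ds=C\,[L^1:U(\rho)]\,d(p^\rho)$. Here $C=p/(p+1)$ if $L$ is
unramified, and $C=(p+1)p^{d-1}/4$ if $L$ is ramified.
\end{proposition}
\begin{proof}
On the branch in question, $w(X)=w(t)/\kappa$. Lift the endomorphism $\delta$ to a power series
$\tilde\delta$, and put $f_j=Y_j-\tilde\delta(X_j)$. For large $j$, (A) gives
$w(Y-\delta X)=p^{2j}v(f_j)$ wherever the left side is below a given bound.

The functions $X_j,Y_j$ are regular parameters of the Drinfeld ring. So $f_j=0$ defines a
discrete valuation ring with uniformizer $X_j$, of ramification index
$1/v(X_j)=\kappa(p-1)p^{2j-2}$. There are $(p-1)p^{j-1}$ geometric components, so $f_j$ has
$\kappa p^{j-1}$ zeros on each. The slope of $v(f_j)$ at $P(\rho)$ counts the zeros beyond
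$P(\rho)$. It is the same at all $L^1$-translates of $P(\rho)$, so it equals
$\kappa p^{j-1}/[L^1:U]$. The principal congruence subgroup has index $p^{3j-2}(p^2-1)$.
Combining these facts gives $ds=p(p+1)\kappa^{-2}[L^1:U]\,d(p^r)$. Finally,
$r=\rho+d+2f$, with $f$ as in (B).
\end{proof}

\begin{lemma}\label{res}
Let $\rho=j\geq1$ with $L$ unramified, or $\rho=j^*>0$ with $L$ ramified and $p$ odd. Let $y,x$
be the suitably rescaled reductions of $a-a_0,\xi$ at $P(\rho)$. Up to Frobenius powers, they
satisfy $y^p-y=x^{p+1}$ in the first case and $y^p-y=x^2$ in the second. An element of
$\SL_2(\Q_p)$ or $D^1$ fixing $P(\rho)$ translates $x$ nontrivially if $\ord c=\rho$.
Otherwise it fixes $x$ and translates $y$, nontrivially exactly when $\ord(u-1)=m$.
\end{lemma}
\begin{proof}
The points $la_0$ in the disc $w(a-a_0)\geq p^mw(a_0)$ reduce to an $\F_p$-line. By
\eqref{jensen}, $Q(a)-t$ reduces to a Frobenius power of $y^p-y$, while $Q(\xi)$ reduces to
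$x^\kappa$. The action is $(a,\xi)\mapsto(ua+\bar c\xi,ca+\bar u\xi)$ for $\SL_2(\Q_p)$, and
$(a,\xi)\mapsto(ua+c\xi,ca+u\xi)$ for $D^1$. Comparing valuations gives the rest.
\end{proof}

\section{Irreducible components on the tree of CM points}
In this section $K=K_{A,B}$ with $A+B=n$. By \emph{length} we mean $\psi$ times the width in
$W(p^n)$, so the length element is $ds/[K:K_P]$. Our aim, here and in Section 5, is the
following local statement.

\begin{theorem}\label{local}
The convex hull in $W(p^n)$ of the ends and of the points of positive genus is $\Theta_n$, with
the stated lengths and residue curves.
\end{theorem}

\subsection{The spine}
The spine is the quotient of the Bruhat--Tits tree by $K$; compare \cite{H}. Its rays lead to
the ends of $W(p^n)$, as both are indexed by $K\backslash\mathbb P^1(\Q_p)$. The path
$v_0,\dots,v_n$ is fixed by $K$. Taking $A=i$, we have
$$v_i=\nu(0,0),\quad e_i=\nu(0,1),\quad e_i'=\nu(1,1),\quad v_i'=\nu(1,2),\quad
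e''=\nu(\pm1,3),\quad v''=\nu(\pm1,4).$$
Let $s_0$ be the $ds$-length of a full edge of the Bruhat--Tits tree. Beyond $v_0$ or $v_n$, the
$j$-th edges form one orbit of size $p^j$. On the side of an inner $v_i$, the $(p-1)p^{j-1}$
$j$-th edges form $o_j$ orbits of equal size, where $o_j$ is the number of square classes in
$(\Z/p^{\min(j,b_i)})^\times$. For $n=1$ the total length is $s_0(p+1)/(p-1)$, and $W(p)$ is an
annulus of width $1$. Hence $s_0=p-1$, and the $j$-th side edges have length $o_jp^{1-j}$.
Summing gives the lengths in the introduction.

At an inner $v_i$, the rescaled reductions of $X,Y$ satisfy $XY^p-X^pY=1$, and $K$ acts through
its diagonal. The invariants $x=XY$ and $y=XY^p$ satisfy $y^2-y=x^{p+1}$. So the residue curve
at $v_i$ dominates $F$.

\subsection{The trees of trace zero}
Consider the rays to the CM points with $\Tr\delta=0$ that leave the Bruhat--Tits tree at the
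root of one of our five trees. The level is $\rho$ for R, S and III. For I and II it is $r$.
In I we have $\ord\delta=1$ and $\ord\theta=d=3$. In II we have $\ord\delta=0$ and
$\ord\theta=d=2$.

\begin{proposition}\label{hull}
In the ranges occurring in $\Theta_n$, these rays form trees with the branching and lengths of
Tables 1 and 2. The residue curves dominate the curves listed in Table 1.
\end{proposition}
\begin{proof}
In these ranges, the terms of \eqref{uc} involving $\beta,\gamma$ have order greater than $m$
and $\rho$, so we may ignore them. Put $i=v(\alpha-1)$. Then $\ord(u-1)=4i-2v(2)$. If
$\alpha\equiv1\pmod{2p}$, then $\ord c=2i$. If $p=2$ and $i=1$, then $\ord c\geq4$. By
Proposition \ref{stab}, the index $[K:K_P]$ between the levels $j$ and $j+1$ is as follows.
\begin{itemize}
\item In R and S it is $(p-1)p^{\lfloor j/2\rfloor}$. In III it is $2^{\lceil j/2\rceil}$.
\item In I it is $1$ for $j\leq4$, and $2^{\lceil j/2\rceil-2}$ for $j\geq5$.
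\item In II it is $1$ for $j\leq2$. For $j\geq3$ it is $2^{\lfloor j/2\rfloor-1}$ before $j^*$
and $2^{\lceil j/2\rceil-1}$ after $j^*$.
\end{itemize}
Proposition \ref{metric} now gives the lengths.

We have $\Tr(\Pi^r\mathcal O_D)=p^{\lceil r/2\rceil}\Z_p$. So among the $p^2$ maximal subballs
of $\delta+\Pi^r\mathcal O_D$, all contain elements of trace zero if $r$ is odd, and exactly $p$
do if $r$ is even. At the root we discard the subballs that meet $\Q_p$. The number of edges at
a given level is the number of balls times $[L^1:U]/[K:K_P]$. This gives the branching.

Next apply Lemma \ref{res}. The group $K_P$ acts trivially in R, at the odd levels of S, and at
the even levels $\geq2$ of III. At the positive even levels of S it acts through a group of
order $p$ which moves $x$. A generator changes the uniformizer $x/y$ at infinity by a term of
order two. The quotient is then an Artin--Schreier cover of the affine line of genus $(p-1)/2$,
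that is, $y^p-y=x^2$.

Finally, let $k\geq3$ be odd in III. At level $k-1$ there are two subballs with
$\ord\Tr\delta=k+1$. They give four edges, along which the index is the same as before. At
level $k$, an element of $K_P$ has $2i\geq k+1$. The first two terms of $u-1$ both have order
$>2k$, or both are congruent to $2^k$ modulo $2^{k+1}$. In either case $\ord(u-1)>2k$, and $K_P$
acts trivially.
\end{proof}

\subsection{Genus calculation}
Let $g_n$ be the genus of $W(p^n)$, so $g_0=g_1=0$. Put $\Delta_n=g_n-2g_{n-1}+g_{n-2}$.

\begin{lemma}\label{genus}
For odd $n\geq3$ we have $\Delta_n=(p^2-1)p^{n-3}$. For odd $p$ we have $\Delta_2=(p-1)/2$, and
$\Delta_n=(p^2-1)p^{n-3}/2$ for even $n\geq4$. For $p=2$ we have $\Delta_2=1$, $\Delta_4=4$,
$\Delta_6=20$, and $\Delta_n=9\cdot2^{n-5}$ for even $n\geq8$.
\end{lemma}
\begin{proof}
Choose a rigid auxiliary level, and let $e$ be the degree of the Hodge bundle. There are
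$(p-1)e$ supersingular points. The open curve of level $\Gamma_0(p^n)$ has Euler characteristic
$-2\psi e$. By \cite[\S12.9]{KM}, a character $\eta$ of conductor $p^f$ of the Igusa tower has
Swan conductor $(p+1)(p^{f-1}-1)/(p-1)$ at each supersingular point. Here we take $f=1$ for
$\eta=1$. Its Euler characteristic on the open ordinary locus is thus $-(p+1)p^{f-1}e$.

The ordinary components of type $i$ contribute the characters $\eta^2$, as $\eta$ runs over the
characters modulo $p^{b_i}$. Each $\eta$ with $\eta^2=1$ also gives an end of $W(p^n)$. Put
$\phi(1)=2p$, and $\phi(\eta)=(p+1)p^{f-1}$ for $\eta\neq1$. Additivity of Euler characteristics
gives
$$2(p-1)(g_n-1)=2\psi-\sum_{i=0}^n\ \sum_{\eta\bmod p^{b_i}}\phi(\eta^2).$$
The second difference of the double sum is zero for odd $n$. For even $n$ it is the sum over the
primitive $\eta$ modulo $p^{n/2}$. The stated values follow.
\end{proof}

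Assign to each curve of positive genus in $\Theta_n$ a \emph{support}, which is a subpath
$v_a,\dots,v_{a+h}$. For index $k$ in the tree at $e_i$, it is centred at $e_i$ and $h=2k+1$. In
the other cases it is centred at $v_i$, with $h=2$ for $v_i$, $h=4$ for $v_i'$, $h=6$ for $v''$
and the trees at $e''$, $h=2k+2$ for S and II, and $h=2k+4$ for III. By the tables, the curves
with a given support have total genus $\Delta_h$. Hence
\begin{equation}\label{total}
\text{the total genus of }\Theta_n\text{ is }\sum_{h=2}^n(n-h+1)\Delta_h=g_n .
\end{equation}

For odd $p$ this proves Theorem \ref{local}. Indeed, there can be no other point of positive
genus, and each domination found above preserves the genus. Each also has a totally ramified
point, because $\xi/a$, respectively $Y/X$, has a pole along only one branch. So each is purely
inseparable. The same argument will apply for $p=2$ once the genus has been exhausted.

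\section{The new components for $p=2$}
\subsection{Reduction to a double cover}
We prove Theorem \ref{local} by induction on $n$. Each proper subpath gives a projection
$W(2^n)\to W(2^h)$. Choose one preimage of every point of $W(2^h)$ that has positive genus and
full support. These preimages are distinct, since they lie at different places relative to the
trees of Section 4. Their total genus is at least $g_n-\Delta_n$. We must find further points,
of total genus at least $\Delta_n$.

Once this is done, all these inequalities are equalities. Each point used then has a single
preimage, of the same genus, and there is no other point of positive genus. By (C), all points on
the path from the spine to such a point also have a single preimage. Widths along the path are
therefore divided by the degree of the projection, so lengths are unchanged. The map of residue
curves is totally ramified towards the spine, hence purely inseparable.

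The case $n=2$ was done in Section 4. Translation by $1$ normalizes $K_{2,2}$ and $K_{3,3}$. For
$n=4$, translate the points already found at $\nu(0,2)$ and in the tree at $\nu(0,1)$. This
gives genus $1+3=\Delta_4$. For $n=6$, translate the curves of index $2$ at $\nu(0,1)$ by $1$,
and translate the tree at $\nu(0,3)$ and the point $\nu(0,4)$ by $\pm1$. This gives genus
$12+6+2=\Delta_6$. These translates are exactly the curves of full support in $\Theta_4$ and
$\Theta_6$.

Two cases remain:
$$\text{I: } n=2k+1,\ k\geq1,\ K=K_{k-1,k};\qquad\text{II: } n=2k+2,\ k\geq3,\ K=K_{k,k}.$$
Put $W=M_K=W(2^{n-2})$. Writing $K=K_{A,k}$, define the character
$\chi(g)=(-1)^{\beta/2^k+\gamma/2^A}$. Its kernel defines a double cover $W'\to W$, through
which $W(2^n)\to W$ factors. This cover splits at the image of $P\in M$ if and only if $\chi$ is
trivial on $K_P$. Its involution is induced by the translation $\tau$ by $2^k$.

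In case II, the tree III supplies genus $3\cdot2^{2k-3}$ with full support. So in both cases
\begin{equation}\label{budget}
\text{the genus still to be found is }3\cdot4^{k-1},\text{ and no more is available.}
\end{equation}
We measure $\lambda$ and distances in $W$ in the unit $2^{-n}$, which is the unit of $\ell$ in
Table 2. Let $P\in W$ be a vertex of level $k$ on the tree of trace zero. By induction, the
branches at $P$ that lead away from the spine are discs. For $k\geq2$ they form, together with
$P$, a closed disc $\mathcal D$. For such a branch $\mathcal B$, let $\mu(\mathcal B)$ be the
genus of its preimage in $W'$.

\subsection{The indices $k=1,2$}
\emph{Index $1$.} The universal deformation is $y^2+axy+y=x^3$. As in \cite{Re}, its points of
order two are $(-z^{-2},-z^{-3})$ with $z^3-az-2=0$, and $W$ is the annulus $0<v(z)<1$. One of
the two covers of level $4$ adjoins the square root of $z^2-8/z$, the discriminant of the
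remaining quadratic factor. The other adjoins the square root of $(1+z^3)/z^4$, the derivative
of $x^3+(ax+1)^2/4$ at the point. So $W'$ is given by $f=(1+z^3)(1-8z^{-3})$.

At $P$ we have $v(z)=1/2$. There $f-1$ has valuation $3/2$, and its reduction has the form
$Z^3+Z^{-3}$. Thus $\lambda(P)=4$ in our unit. In each of the three branches of $T$, the whole of
$K$ fixes the point of level $2$, and the elements with $\chi=-1$ move the next balls. So the
cover splits after distance $2$ along $T$. By \eqref{int}, each branch has $\mu\geq1$, and by
\eqref{budget} $\mu=1$. Using \eqref{int} again, the point of genus one lies at distance $4/3$,
and the path to it leaves $T$ at distance $1$.

\medskip\noindent\emph{Index $2$.} The ball of $P$ contains a uniformizer $\delta_1$ with
$\Tr\delta_1\equiv2\pmod4$. Its field $L_1$ has $d=2$. On the ray to $\delta_1$, formula
\eqref{uc} shows that $K$ fixes level $3^*$, and that $-1$ and $\tau$ both exchange the two
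branches of $T$ there. So $-\tau$ fixes level $4$, which is at distance $4+2(16-8)=20$. Hence
$\lambda(P)\geq20$. On a ray of trace zero, $K$ fixes level $4$, at distance $12$. The cover
splits beyond it, because $\chi=-1$ forces $\ord c=1$.

Let $\mathcal B$ be a branch of trace zero. There are six of these as $P$ varies. In the
coordinates of $\delta_1$, the CM points of $\mathcal B$ are given by $\xi=za$ with
$z\equiv\omega\pmod\Pi$, where $\omega$ is a primitive cube root of unity. Consider the commuting
maps $(a,\xi)\mapsto(l_1a,l_2\xi)$ with $l_1,l_2\in L_1^1$. By Hilbert's Theorem 90, they come
from elements of $\mathcal G$ whose first component fixes $\delta_1$. Such a component
normalizes the Iwahori filtration, hence also $K$ and $\ker\chi$.

These maps send $z$ to $l_2zl_1^{-1}$. Take $l$ with $\ord(l-1)=1$. Then $\sigma_1=(l,1)$ and
$\sigma_2=(1,l)$ translate the four balls at level $3$ by elements of $\F_4$ with ratio
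$\omega^{\pm1}$. A fixed point gives a $D$-linear relation between $X$ and $Y$, so it is a CM
point. Therefore $\sigma_1,\sigma_2,\sigma_1\sigma_2$ have no fixed point in $\mathcal B$, and
each has $R=4$ in Lemma \ref{disp}.

Positive genus beyond distance $4$ thus forces $\mu(\mathcal B)\geq4$. Otherwise \eqref{int}
gives $20\leq4(1+2\mu(\mathcal B))$. So $\mu(\mathcal B)\geq2$, with equality by
\eqref{budget}. There is then a single point of genus two, at distance $4$, and $\lambda(P)=20$.
Since $20=12+4\cdot2$, the path to this point leaves $T$ at distance $2$.

Its curve has the form $y^2+y=x^5+bx^3$. We show that $b=0$. At the vertex of level $3$, let
$\varphi$ be the reduction of $(Y-\delta X)^{1/8}/X$, which is $K$-invariant. It takes the four
values in $\F_4$ on the four balls. Each $\varphi-s$ with $s\in\F_4$ has just one zero and one
pole, since valuations of $D$-linear forms are locally constant off $T$. So $\varphi$ is a
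Frobenius power of an affine coordinate. For a coordinate $\zeta$ on $\mathcal B$, the unit
$(\sigma_1\zeta-\zeta)/(\sigma_2\zeta-\zeta)$ has constant reduction, which must therefore be
$\omega^{\pm1}$. Hence the curve has commuting automorphisms over $x\mapsto x+s$ and
$x\mapsto x+\omega s$, for some $s\neq0$.

Translation by $s$ lifts exactly when $s^{16}+b^4s^8+b^2s^2+s=0$. The lift adds
$\sqrt s\,x^2+(s^4+bs^2)x$ and a constant to $y$. The equations for $s$ and $\omega s$ give
$s^{16}=s$. The commutator of the two lifts is then $y\mapsto y+bs^3$. So $b=0$.

\subsection{The indices $k\geq3$}
Put $m_0=2k-d$. This is the value of $m$ at level $(k+d-1)^*$. Let $\delta$ be any element of
the ball of $P$, so that $\ord\Tr\delta\geq k$. Call its branch \emph{long} if $k$ is even and
exactly one of the conditions $d=2$ and $\ord\Tr\delta=k$ holds. Otherwise call it \emph{short}.
In Table 4, $\ell=\ell(k)$, and the short branches are counted over all $P$. Their number times
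$\mu_0$ is $3\cdot4^{k-1}$.

\begin{center}\small
\begin{tabular}{|l|c|c|c|c|c|}\hline
case&short branches&$\mu_0$&$R_0$&$R_1$&halving distances\\ \hline
I, $k=3$&$24$&$2$&$40$&$56$&$8,\ 24$\\
I, $k=4$&$48$&$4$&$128$&$192$&$16,\ 32$\\
I, $k\geq5$ odd&$3\cdot4^{k-2}$&$4$&$23\ell$&$31\ell$&$\ell,\ 3\ell,\ 7\ell$\\
I, $k\geq6$ even&$3\cdot4^{k-2}$&$4$&$17\ell$&$25\ell$&$\ell,\ 3\ell,\ 5\ell$\\
II, $k$ odd&$3\cdot4^{k-1}$&$1$&$4\ell$&$6\ell$&$2\ell$\\
II, $k$ even&$6\cdot4^{k-2}$&$2$&$7\ell$&$11\ell$&$\ell,\ 3\ell$\\ \hline
\end{tabular}\\[3pt]
Table 4: Distances from $P$.
\end{center}

\begin{lemma}\label{exit}
On the ray to $\delta$, the levels $(k+d-1)^*$ and $k+d$ are at distances $R_0$ and $R_1$ from
$P$. The cover is nonsplit exactly up to $R_0$ on a short branch, and exactly up to $R_1$ on a
long branch.
\end{lemma}
\begin{proof}
In \eqref{uc}, the terms linear in $\beta,\gamma$ have order $\geq m_0$, with equality exactly
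when $\chi(g)=-1$. The term $\beta\gamma/2\alpha$ has larger order. Put
$i=v(\alpha-\epsilon)-1$. The trace term has order $2i+\ord\Tr\delta-d$. If $2i\geq k$, this is
at least $m_0$. If $2i<k$, then $g$ can fix only points with $\rho\leq2i$, and there
$m\leq4i-d+1\leq2i+k-d$. So up to level $(k+d-1)^*$, the indices $[K:K_P]$ and the lengths are
those of Proposition \ref{hull}. At that level, $\tau$ exchanges the two branches of $T$. The
next half-edge is therefore as long as the preceding one. Table 2 now gives $R_0$ and $R_1$.

An element fixing level $(k+d-1)^*$ has $\alpha\equiv1\pmod4$ and $2i\geq k$. The residue field
of $L$ is $\F_2$. So this element fixes level $k+d$ if an even number of the three terms of $u-1$
have order $m_0$, and otherwise it exchanges the two branches. The first term has order $m_0$
exactly when $2i=k$ and $d=2$. The second has order $m_0$ exactly when $2i=k=\ord\Tr\delta$.
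Hence an element with $\chi=-1$ fixing a point beyond $R_0$ exists exactly on the long branches.
On those branches, an element fixing a point beyond level $k+d$ has $2i>k$, and so $\chi=1$.
\end{proof}

Let $\Sigma\subset\mathcal G$ be the group of pairs $(\diag(s,1),h)$ with $s\in\Z_2^\times$. It
contains $D^1$ and acts on $W'\to W$.

\begin{lemma}\label{half}
\begin{enumerate}
\item If $\sigma\in\Sigma$ fixes a $\C_2$-point of $\mathcal D$, then it acts on $W$ as an
element $h'\in D^1$ with $\ord(h'-1)\geq m_0+2$.
\item Let $q_0$ be a halving distance. Along any path from $P$ in $\mathcal D$, the value of
$\mu(q)$ just after $q_0$ is at most half of its value just before $q_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. After multiplication by an element of $K$, we get a pair $(g,h)$ fixing a point of $M$. We
may assume that $\epsilon=1$, and that the point is some $P_\delta$, since otherwise the pair is
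trivial. Then $h^{-1}=1+\gamma\delta$ and
$\det g=1+\gamma\Tr\delta+\gamma^2\Nr\delta\in1+2^{A+2}\Z_2$. Write $\det g=s^2$ with
$s\in1+2^{A+1}\Z_2$. Then $g/s\in K$, and $h'=sh$ satisfies
$\ord(h'-1)\geq2A+\ord\delta=m_0+2$.

2. First, $\Sigma$ is transitive on the CM points of trace zero with given $\ord\delta$ and given
isomorphism class of $L$. Indeed, let $\delta'=s\,e\delta e^{-1}$ with $s\in\Z_2^\times$, and
let $0\neq j\in L^\perp$. For $l\in L^\times$, both $(\diag(s,1),el)$ and $(\diag(-s,1),ejl)$
carry $\delta$ to $\delta'$. As $-\Nr j$ is not a norm from $L$, one such pair lies in
$\mathcal G$. Moreover, $L^1$ is transitive on the points with given $\delta$.

At distance $q_0$, the tree of trace zero has two branches that contain such points with
isomorphic fields. At a starred level this is clear. At an integral level $r$, conjugation by a
suitable element of $1+\Pi^{r-1}\mathcal O_D$ moves $\delta$ to another subball. This gives
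another branch unless $K$ permutes the subballs, which happens only in case I with $r\geq7$. In
that case all the fields in question are isomorphic, as the numbers $\delta^2$ agree modulo
$16$.

So some $\sigma\in\Sigma$ fixes the vertex at distance $q_0$ and moves a branch there. The
element $h'$ in 1 has $u-1$ and $c$ of order $\geq m_0$, so it fixes the rays of trace zero up to
$R_0>q_0$. Hence $\sigma$ has no fixed point in $\mathcal D$, and $R(\sigma)=q_0$. By
Lemma \ref{disp}, $\sigma$ fixes every point at distance $q_0$. It carries each outgoing branch
at such a point to a different one, with the same $\mu$.
\end{proof}

\begin{lemma}\label{depth}
We have $\lambda(P)\geq R_1$.
\end{lemma}
\begin{proof}
For even $k$, apply \eqref{int} to a long branch.

Let $k$ be odd, and take $\delta$ of trace zero. Choose $z\in L^\perp$ with $\ord z=k$, and
$s\in1+4\Z_2$ with $s^2+\Nr z=1$. Then $h=s+z$ lies in $D^1$, and $\ord(s-1)=2k-2\geq m_0$. By
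Lemma \ref{half}.1, $h$ has no fixed point in $\mathcal D$. Since $k$ is odd, there is $\delta'$
of trace zero with $\delta'\equiv\delta+z\omega\pmod{\Pi^{k+1}}$.

Relative to $\delta$, the element $h$ has $(u,c)=(s,z)$. Relative to $\delta'$ it has
$(u,c)=(s+z',z-z')$, where $z'=\Tr(z\delta')/2\delta'$ has order exactly $m_0$. So
$\ord c\geq k$ on both rays, while $\ord(u-1)=m_0$ on exactly one of them. Thus $h$ fixes level
$k+d$ on one ray, and $h\tau$ fixes it on the other. The cover splits at both points, so neither
lift fixes all the points above them. Lemma \ref{disp}.2 gives $\lambda(P)\geq R(h)\geq R_1$.
\end{proof}

\begin{proposition}
Every short branch has $\mu=\mu_0$, and the points of positive genus are placed as in Table 3.
\end{proposition}
\begin{proof}
Let $\mathcal B$ be short. Since $\lambda(P)>R_0$, we have $\mu(\mathcal B)>0$. We apply
\eqref{int} to a path ending below a point of positive genus.

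\emph{The last four rows of Table 4.} Suppose that $\mu(\mathcal B)\leq\mu_0$. After the $i$-th
halving distance we have $\mu(q)\leq\mu_0/2^i$. So the path ends at or before the last halving
distance, and in the four cases $\lambda(P)/\ell$ is at most
$$9+5\cdot2+3\cdot4,\qquad9+5\cdot2+3\cdot2,\qquad3\cdot2,\qquad5+3\cdot2 .$$
These numbers equal $R_1/\ell$. By Lemma \ref{depth}, equality holds throughout. Thus
$\mu(\mathcal B)\geq\mu_0$ always, and $\mu(\mathcal B)=\mu_0$ by \eqref{budget}. The paths fork
in two at each halving distance but the last, where they end in points of genus one.

If $\mathcal B$ contains rays of trace zero, then \eqref{int} gives
$\int\mu\,dq=(R_1-R_0)/2=\mu_0\ell$ along each of them. So the paths leave these rays exactly at
distance $\ell$, that is, at level $k^*$.

\emph{Case I with $k=4$.} If $\mu(\mathcal B)\leq3$, then $\lambda(P)\leq7\cdot16+3\cdot16<192$.
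So $\mu(\mathcal B)=4$ by \eqref{budget}. The long branches then have $\mu=0$, and hence
$\lambda(P)=192$.

Take $\delta$ of trace zero, and $l\in L^1\subset D^1$ with $\ord(l-1)=3$. Then
$\ord(l^2-1)=5=m_0$, and neither $l$ nor $l^2$ has a fixed point in $\mathcal D$. The element
$l$ fixes level $5^*$, so $R(l)\geq32$. The element $l^2\tau$ fixes level $7$ and has
$\ord c=5$, so it fixes level $7^*$. Hence $R(l^2)>192$. By Lemma \ref{disp}.2, $l^2$ acts as
$\tau$ on every residue curve of positive genus over $\mathcal D$. At a distance less than $32$,
the element $l$ would act trivially on the line below such a curve, and $l^2$ would act trivially
on the curve itself. So the path has length at least $32$.

If the path were longer, Lemma \ref{half} would give $\lambda(P)>9\cdot16+5\cdot16>192$. So its
length is $32$, and $\int\mu\,dq=80$. If $\mu\geq2$ somewhere on $(16,32)$, then $\mu=4$ on
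$(0,16)$ and the integral exceeds $80$. Hence $\mu=1$ on $(16,32)$ and $\mu=4$ on $(0,16)$.
Since $192=128+8\cdot8$, the paths leave the rays of trace zero at distance $8$.

\emph{Case I with $k=3$.} If $\mu(\mathcal B)=1$, then $\lambda(P)\leq24$. So
$\mu(\mathcal B)=2$ by \eqref{budget}, and the genus of $W(2^7)$ is exhausted.

To compute $\lambda(P)$, let $P_2$ be the vertex of level $2$ before $P$. Follow the ray to
$\delta_1$ from Section 5.2, whose branch carries no genus. Every element of $K=K_{2,3}$ has
$\ord c\geq4$, with equality if $\chi=-1$, and $K$ fixes level $3^*$. The branches of $T$ at the
levels $3^*,4^*,5^*$ are exchanged by $-1,\tau,\tau^2$ respectively. Those at $4^*$ are also
exchanged by $\diag(5,1/5)$. So the cover is nonsplit exactly up to level $6$, and
$$\lambda(P_2)=4+2(64-8)=116 .$$
By \eqref{slope}, the slopes on the two half-edges from $P_2$ to $P$ are
$1+2\cdot10-4\cdot2=13$ and $1+2\cdot8=17$. Hence $\lambda(P)=116-26-34=56$.

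Since $56>5\cdot8$, the path is longer than $8$. By Lemma \ref{half}, it forks at distance $8$,
and it then continues for $(56-40)/3=16/3$. Since $56=R_0+4\cdot4$, it leaves the rays of trace
zero at distance $4$.
\end{proof}

This completes the induction and the proof of Theorem \ref{local}.

\section{Stable reduction of $X_0(Np^n)$}
\subsection{Extra automorphisms}
The group $G_{\mathfrak s}$ acts through $D^1/\{\pm1\}$. It is cyclic of order at most $3$ for
$p\geq5$. It is contained in $S_3$ for $p=3$ and in $A_4$ for $p=2$.

\begin{proposition}\label{aut}
Let $1\neq h\in G_{\mathfrak s}$. Then $h$ fixes the spine. If its order $e$ is prime to $p$, it
fixes nothing else, and it acts on each curve $F$ of the spine by $x\mapsto\zeta_ex$. If $h$ has
order $p$, it acts trivially on these curves, and its remaining fixed points are as follows.
\begin{enumerate}
\item Let $p=3$. In S, $h$ fixes the points up to level $1$, where the quotient curves are
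$y^3-y=x^2$. In R, it fixes the points up to level $0^*$. It acts on six of the eight curves
there with rational quotient. On the other two it acts trivially, and it fixes the edges from
them up to level $1$.
\item Let $p=2$. In III, $h$ fixes the points up to level $1$. In I and II, it fixes the points
up to level $2$ and the tails of index $1$. The three involutions of $A_4$ correspond
bijectively to the three branches at the root. In its own branch, $h$ also fixes the points up
to level $3$ and the tails of index $2$, whose curves have quotient $F$. It acts trivially on the
curve of index $1$ in its own branch, and as $-1$ on the other two.
\end{enumerate}
\end{proposition}
\begin{proof}
The group $D^1$ fixes the Bruhat--Tits tree. An element $h$ multiplies the reductions of $X,Y$
by its residue in $\F_{p^2}$, which gives the action on $F$. The reduction of $X$ is constant on
a branch of $T$ leaving the spine, and $K$ changes it only by $\F_p^\times$. This settles the
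elements of order prime to $p$.

If $h$ has order $p$, we may take $\ord(h-1)=1$. For unramified $L$ we then have $\ord c=1$ and
$\ord(u-1)\geq2$. For $p=3$ and ramified $L$, we have $\ord(u-1)=1$ unless $\delta$ and $h-1$
are orthogonal modulo $\Pi^2$. This holds for two of the eight classes of $\delta$, and for them
$\ord c=1$. Proposition \ref{stab} and Lemma \ref{res} now give 1 and the assertion on III.

In I and II, let $\varpi$ be the uniformizer $\delta$, respectively $\delta-1$. The branch of $h$
is defined by $\varpi\equiv h-1\pmod{\Pi^2}$. The element $h\delta-\delta h$ has order $2$ off
this branch and order $\geq3$ on it. In I its order is exactly $3$ on the branch, because
$(\delta-h+1)/2$ has odd trace. In II, fixing a point beyond level $3$ would require
$\ord(h-1)\geq2$. This gives the fixed sets.

Projections and translations commute with $D^1$. So the actions on the curves of index $1$ and
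$2$ can be computed in $W(8)$ and $W(32)$. The group $A_4$ is transitive on the six curves of
genus two, and nothing else contributes to the genus of $X_0(32)$, which is one. So their
quotients by the stabilizers are supersingular elliptic curves.

The four-group $V\subset A_4$ acts on a curve of index $1$ through $\{\pm1\}$, since $-1$ is the
only involution fixing the node. This action is nontrivial, because $X_0(8)$ has genus zero. The
element $\bigl(\left(\begin{smallmatrix}0&-2\\1&0\end{smallmatrix}\right),(1+h)^{-1}\bigr)$ of
$\mathcal G$ acts on $W(8)$ and preserves the branch of $h$. It centralizes $h$ and exchanges the
other two involutions of $V$. So on this branch the kernel of the action is generated by $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Add a full auxiliary level structure prime to $p$. By \cite[Ch.~13]{KM}, the normalized model
over the integers of $\C_p$ is smooth away from the supersingular points, with the ordinary
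components described in the introduction. Each supersingular tube is a copy of $W(p^n)$. By
Theorem \ref{local} and (C), the complement of the vertices of $\Theta_n$ in this tube is a
disjoint union of discs and annuli. These vertices and the ordinary components therefore define a
semistable model. It is equivariant for the Galois group of the auxiliary level. Its quotient is
semistable, and the width of each node is multiplied by the order of its stabilizer
\cite[Prop.~10.3.48]{Liu}. The stabilizer of a tube over $\mathfrak s$ is $G_{\mathfrak s}$.
\end{proof}

\subsection{Intersection data}
Take $n=4$ and $p\geq5$. The vertices $v_1,v_2,v_3$ and $e_1,e_2$ are the components $\mathbf Y$
and $\mathbf Z$ of \cite{T}. With $i=|G_{\mathfrak s}|$, the widths are
$$\frac{i}{p^2(p+1)},\qquad\frac{2i}{p^2(p^2-1)},\qquad\frac{(p-1)i}{2p^3(p+1)},\qquad
\frac1{4p^3},\qquad\frac1{p^2(p+1)} .$$
They belong, in this order, to the outer ordinary components, the inner ordinary components, the
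path $v_1,\dots,v_3$, the tails $y^p-y=x^2$ and the tails $y^p-y=x^{p+1}$. For $i=1$ these are
the values in \cite[Table 5]{T}. That table also multiplies the last two widths by $i$. We find
no such factor, because $G_{\mathfrak s}$ permutes the tails freely.

For $p=2$ and $N=1$ we have $G_{\mathfrak s}=A_4$. The theorem shows that the stable reduction of
the Fermat quartic $X_0(64)$ is a line with three elliptic tails, each attached with width $1/8$.
The stable reductions of $X_0(128)$ and $X_0(256)$ are trees of rational curves with $9$ and $21$
elliptic tails. That of $X_0(96)$ at $2$ contains five copies of $y^2+y=x^3$ and two copies of
$y^2+y=x^5$.

\begin{thebibliography}{CTT}\small
\bibitem[BCD]{BCD} D. Banerjee, C. Chaudhuri and D. Das, Semistable models of $X_0(p^r)$ over number fields, arXiv:2612.40692.
\bibitem[BW]{BW} M. Boyarchenko and J. Weinstein, Maximal varieties and the local Langlands correspondence for $GL(n)$, J. Amer. Math. Soc. 29 (2016).
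\bibitem[Ca]{Ca} H. Carayol, Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert, Ann. Sci. \'Ec. Norm. Sup. 19 (1986).
\bibitem[CM]{CM} K. McMurdy and R. Coleman, Stable reduction of $X_0(p^3)$, Algebra Number Theory 4 (2010).
\bibitem[CM2]{CM2} R. Coleman and K. McMurdy, Fake CM and the stable model of $X_0(Np^3)$, Doc. Math., Extra Vol. Coates (2006).
\bibitem[CTT]{CTT} A. Cohen, M. Temkin and D. Trushin, Morphisms of Berkovich curves and the different function, Adv. Math. 303 (2016).
\bibitem[Da]{Da} J.-F. Dat, Th\'eorie de Lubin--Tate non-ab\'elienne et repr\'esentations elliptiques, Invent. Math. 169 (2007).
\bibitem[DR]{DR} P. Deligne and M. Rapoport, Les sch\'emas de modules de courbes elliptiques, Lecture Notes in Math. 349 (1973).
\bibitem[E]{E} B. Edixhoven, Minimal resolution and stable reduction of $X_0(N)$, Ann. Inst. Fourier 40 (1990).
\bibitem[FJ]{FJ} C. Favre and M. Jonsson, The valuative tree, Lecture Notes in Math. 1853 (2004).
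\bibitem[H]{H} P. A. Helminck, Toric ranks and component groups of modular curves, arXiv:2403.09995.
\bibitem[IT]{IT} N. Imai and T. Tsushima, Stable models of Lubin--Tate curves with level three, arXiv:1111.1893.
\bibitem[KM]{KM} N. Katz and B. Mazur, Arithmetic moduli of elliptic curves, Ann. of Math. Studies 108 (1985).
\bibitem[Li]{Li} Q. Li, An intersection formula for CM cycles on Lubin--Tate spaces, Duke Math. J. 171 (2022).
\bibitem[Liu]{Liu} Q. Liu, Algebraic geometry and arithmetic curves, Oxford Univ. Press (2002).
\bibitem[Ra]{Ra} M. Raynaud, $p$-groupes et r\'eduction semi-stable des courbes, The Grothendieck Festschrift III (1990).
\bibitem[Re]{Re} C. Rezk, Power operations for Morava $E$-theory of height 2 at the prime 2, arXiv:0812.1320.
\bibitem[T]{T} T. Tsushima, Stable reduction of $X_0(p^4)$, arXiv:1109.4378.
\bibitem[T2]{T2} T. Tsushima, On the stable reduction of $X_0(5^4)$ and $X_0(7^4)$, RIMS K\^oky\^uroku Bessatsu B32 (2012).
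\bibitem[W]{W} J. Weinstein, Semistable models for modular curves of arbitrary level, Invent. Math. 205 (2016).
\end{thebibliography}
\end{document}
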